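\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
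\newcommand{\calU}{\mathcal{U}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Attr}{Attr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}

\title[A Langlands duality of elliptic stable envelopes]
{A Langlands duality of elliptic stable envelopes on parabolic Slodowy varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two parabolic subgroups of a reductive group determine a parabolic Slodowy variety. Taken in the opposite order, they determine one for the Langlands dual group. We prove, in every Lie type, that the elliptic stable envelopes of these two varieties satisfy the 3d mirror symmetry conjectured by Aganagic and Okounkov, and we construct their duality interface. The two sides are linked by the Demazure-Lusztig operators with dynamical parameters.
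\end{abstract}

\maketitle

\section{Introduction}

Elliptic stable envelopes were defined by Aganagic and Okounkov \cite{AO21}, and in greater generality by Okounkov \cite{O21}. For a symplectic resolution $X$ with finitely many torus fixed points, they are elliptic cohomology classes $\Stab(w)$, one for each fixed point. They depend on equivariant parameters $\bfa$, K\"ahler parameters $\bfz$, and the weight $\hbar$ of the symplectic form. The 3d mirror symmetry conjecture of Aganagic and Okounkov predicts that $X$ and its symplectic dual $X^!$ satisfy
\begin{equation}\label{eq:intro}
\frac{\Stab(w)|_v}{\Stab(v)|_v}(\bfa,\bfz,\hbar)
=\pm\frac{\Stab^!(v^!)|_{w^!}}{\Stab^!(w^!)|_{w^!}}(\bfz,\bfa,-\hbar)
\end{equation}
for a bijection $w\mapsto w^!$ of fixed points. Its stronger form asks for one regular elliptic class on $X\times X^!$, the \emph{duality interface}, which restricts to the stable envelopes of both factors. See \cite[\S~1.2]{BR25} and \cite[Definition~1]{KS20} for the two formulations. In this paper we prove both for the parabolic Slodowy varieties of an arbitrary reductive group $G$.

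These varieties are indexed by two sets $I,J$ of simple roots. The variety $X_G(I,J)$ is the preimage in $T^*(G/P_J)$ of the Slodowy slice at a principal nilpotent element of the Levi subalgebra $\fl_I$. Its expected mirror is obtained by passing to the Langlands dual group and interchanging $I$ and $J$. This is one of the basic families of examples in the subject \cite{GW09,BLPW16,HKM24}.

Mirror symmetry of stable envelopes was established by Rim\'anyi, Smirnov, Varchenko and Zhou for cotangent bundles of Grassmannians and of full flag varieties of type $A$ \cite{RSVZ22,RSVZ19}, and by Smirnov and Zhou for hypertoric varieties \cite{SZ22}. Botta and Rim\'anyi \cite{BR25} proved \eqref{eq:intro} for bow varieties of finite type $A$, which include the parabolic Slodowy varieties of type $A$. Their proof does not go through an interface. For general $G$, Rim\'anyi and Weber \cite{RW22} proved a duality of elliptic Schubert classes that amounts to the case $I=J=\emptyset$ (see also \cite{LZZ23}). To our knowledge, that was the only case known in arbitrary type, and even the case of $T^*(G/P)$ was open.

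Our method uses operators that also appear in the work of Zhao and Zhong \cite{ZZ23} on the Fourier-Mukai transform of elliptic Hecke algebras. They twist the residue construction of \cite{GKV97} by the Poincar\'e bundle, and observe that the dynamical Demazure-Lusztig operators of \cite{RW20} are then the Weyl group elements of the Langlands dual Hecke algebra. The dynamical algebra thus sits between two non-dynamical ones. Similarly, these operators link $X$ and $X^!$. In \S~\ref{sec:res}, the residue conditions identify the stable envelopes of $T^*(G/B)$ with one orbit of this dual Weyl group. In \S~\ref{sec:steps}, we specialize the simple roots in $I$ to $-\hbar$ and the simple coroots in $J$ to $\hbar$. The stable envelopes of $X_G(I,J)$ then form a submatrix of those of $T^*(G/B)$ (Theorem~\ref{thm:sub}). The rows and columns of the submatrix are the elements that are shortest for $W_I$ on the left and longest for $W_J$ on the right, and this condition is symmetric under Langlands duality.

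The identity \eqref{eq:intro} is Theorem~\ref{thm:main}, and the interface is constructed in Theorem~\ref{thm:interface}. As a consequence, the poles of the stable envelopes in the K\"ahler parameters are bounded by the tangent weights of the mirror (Corollary~\ref{cor:poles}). Throughout, the equivariant and K\"ahler parameters are those supplied by $G$ (see Remark~\ref{rem:scope}).

\section{Parabolic Slodowy varieties}

\subsection{Setup}
Let $G$ be a connected complex reductive group with Lie algebra $\fg$, and let $T\subset B$ be a maximal torus and a Borel subgroup. We write $X^*,X_*$ for the character and cocharacter lattices, and $\Sigma\subset\Phi^+\subset\Phi$ for the simple roots, the roots of $B$, and all roots. The Weyl group $W$ has length function $\ell$, Bruhat order $\le$, identity $1$ and longest element $w_0$. Put $\Phi(v)=v\Phi^-\cap\Phi^+$.

A subset $I\subset\Sigma$ determines $\Phi_I$, $W_I$, a standard parabolic subgroup $P_I$ with Levi factor $L_I$, and the half-sums $\rho_I,\rho_I^\vee$ of the positive roots and coroots of $L_I$. The nilradical of the Lie algebra of $P_I$ is $\fn_I$. We abbreviate $\fn=\fn_\emptyset$, $\rho=\rho_\Sigma$ and $\rho^\vee=\rho^\vee_\Sigma$. For $a\in X_*\otimes\bbC$, $z\in X^*\otimes\bbC$ and $\ga\in\Phi$, let
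\[
a_\ga=\lag\ga,a\rag,\qquad z_\ga=\lag z,\ga^\vee\rag .
\]

Fix $E=\bbC/(\bbZ+\bbZ\tau)$. Let $\Gamma$ be a lattice with a $\bbZ$-valued symmetric bilinear form $Q$, which we record by the polynomial $Q(u)=Q(u,u)$. A meromorphic function $F$ on $\Gamma\otimes\bbC$ has \emph{index} $Q$ if
\begin{equation}\label{eq:index}
F(u+m+n\tau)=(-1)^{Q(m)+Q(n)}\exp\big(-\pi i\tau Q(n)-2\pi iQ(n,u)\big)F(u)
\end{equation}
for $m,n\in\Gamma$. Such functions are the rational sections of a line bundle $\calL(Q)$ on $\Gamma\otimes E$, which is also said to have index $Q$. For example, the Poincar\'e bundle has index $2\lag z,a\rag$.

Let $\theta$ be the odd Jacobi theta function with $\theta'(0)=1$. It has index $u^2$ and simple zeros on $\bbZ+\bbZ\tau$, and
\begin{equation}\label{eq:wp}
\theta(u+u')\theta(u-u')=\theta(u)^2\theta(u')^2\big(\wp(u')-\wp(u)\big).
\end{equation}
For a representation $V$ of a torus, $\theta(V)$ is the product of $\theta(\chi)$ over the weights $\chi$ of $V$.

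\subsection{The varieties}
Fix $I,J\subset\Sigma$, and write $L=L_I$, $\fl=\operatorname{Lie}L$, $P=P_J$. Decompose $\fg=\fu^-\oplus\fl\oplus\fu$ with $\fu=\fn_I$. The moment map of
\[
Y=T^*(G/P)=\{(gP,y): y\in\Ad(g)\fn_J\}
\]
is the projective morphism $\mu(gP,y)=y$. Let $t\in\bbC^*$ act by $y\mapsto t^2y$. We denote the additive coordinate of this $\bbC^*$ by $\ep$, and put $\hbar=2\ep$. The weights of $T\times\bbC^*$ on the tangent space at $(vP,0)$ are
\begin{equation}\label{eq:weights}
-a_{v\be},\quad \hbar+a_{v\be},\qquad \be\in\Phi^+\setminus\Phi_J .
\end{equation}

Let $(e,2\rho_I^\vee,f)$ be a principal $\mathfrak{sl}_2$-triple of $\fl$, and let $S=e+\fg^f$ be the Slodowy slice. The \emph{parabolic Slodowy variety} is
\[
X=X_G(I,J)=\mu^{-1}(S).
\]
Since $S$ is transverse to the adjoint orbits, $\mu$ is transverse to $S$, and $X$ is smooth. It is symplectic, and we do not assume that it is connected. Note that $X_G(\emptyset,J)=Y$.

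Let $A$ be the identity component of the center of $L$. The torus $\bfT=A\times\bbC^*$ acts on $X$ through
\[
\bfT\to T\times\bbC^*,\qquad (g,t)\mapsto(g\,t^{-2\rho_I^\vee},t).
\]
Its second factor contracts $S$ to $e$. Let $X^*(P)\subset X^*$ be the character lattice of $P$, and put
\[
\fA=X_*(A)\otimes E,\qquad \fK=X^*(P)\otimes E .
\]
Their coordinates $\bfa$ and $\bfz$ are the equivariant and the K\"ahler parameters. In every formula concerning $X_G(I,J)$, the letters $a$ and $z$ stand for
\begin{equation}\label{eq:spec}
a=\bfa-\hbar\rho_I^\vee,\qquad z=\bfz+\hbar\rho_J .
\end{equation}

The elements $\sigma=2\rho^\vee-2\rho_I^\vee\in X_*(A)$ and $\lambda=2\rho-2\rho_J\in X^*(P)$ are dominant, with stabilizers $W_I$ and $W_J$. Attracting and repelling directions on $X$ are taken with respect to $\sigma(t)$ as $t\to0$. This is no loss of generality, because a generic cocharacter of $A$ defines a parabolic subgroup with Levi factor $L$, and that subgroup is conjugate to a standard one.

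Define
\[
W(I,J)=\{v\in W: v^{-1}I\subset\Phi^+,\ vJ\subset\Phi^-\}.
\]
The two conditions force $v^{-1}\Phi_I^+\subset\Phi^+\setminus\Phi_J$, so $p_v=(vP,e)$ is a $\bfT$-fixed point of $X$. Let $\Attr_v$ be its attracting set, and $\Attr$ the union of these sets. Let $N_v^-$ be the repelling part of $T_{p_v}X$, and $D_v^{I,J}=\theta(N_v^-)$. When $I=J=\emptyset$ we omit the superscript, so that
\[
D_v=\prod_{\ga\in\Phi^+\setminus\Phi(v)}\theta(-a_\ga)\prod_{\ga\in\Phi(v)}\theta(\hbar-a_\ga).
\]
Finally, let $R=(\fg^f+\fu^-)/\fg^f$, with the action of $\bfT$ induced from the one on $\fg$ for which $\mu$ is equivariant, and let
\[
\kappa=\prod_{\ga\in\Phi_I^+}\theta(\hgt(\ga)\hbar).
\]

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item The map $v\mapsto p_v$ is a bijection from $W(I,J)$ to $X^A=X^\sigma$. Distinct elements of $W(I,J)$ lie in distinct double cosets $W_IvW_J$.
\item We have $\Attr=\mu^{-1}(e+\fu^f)$ and $e+\fu^f=\fn\cap(S+\fu^-)$. In particular, $\Attr$ is closed.
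\item If $p_v\in\overline{\Attr_w}$, then $v\le w$. If $v<w$ in $W(I,J)$, then $\lag v\lambda-w\lambda,\sigma\rag>0$.
\item For $v\in W(I,J)$, we have
\[
D_v=D_v^{\emptyset,J}\prod_{\be\in\Phi_J^+}\theta(\hbar+a_{v\be}),\qquad
D_v^{\emptyset,J}\big|_{a=\bfa-\hbar\rho_I^\vee}=\kappa\,\theta(R)\,D_v^{I,J}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1). Both $A$ and $\sigma$ have fixed locus $\fl$ in $\fg$. Their fixed components in $G/P$ are the flag varieties $LwP/P$ of $L$, one for each double coset. The only nilpotent element of the Kostant slice $e+\fl^f$ is $e$. So a fixed point of $X$ is a pair $(gP,e)$ such that $e$ lies in the nilradical of the parabolic subalgebra $\operatorname{Lie}(L\cap gPg^{-1})$ of $\fl$. As $e$ is principal, this subalgebra must be $\operatorname{Lie}(L\cap B)$. Each component therefore contributes at most one point. That point is $T$-fixed in $G/P$, hence of the form $vP$, and the condition on it is $\Phi_I^+\subset v(\Phi^+\setminus\Phi_J)$. Taking $v$ longest in $vW_J$ gives the assertion.

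(2). Since $\mu$ is proper, a point of $X$ has a limit if and only if its image lies in $e+\fl^f+\fu^f$. The limit of the image is nilpotent, so the component in $\fl^f$ is zero. For the second equality, note that $S+\fu^-=e+(\fu^-\oplus\fl^f\oplus\fu^f)$. Moreover $\fl^f\cap\fn=0$, because $2\rho_I^\vee$ has non-positive weights on $\fl^f$ and positive weights on $\fl\cap\fn$.

(3). The set $\Attr_w$ lies over $P_IwP/P$. Hence $v\le w_Iw$, where $w_I$ is the longest element of $W_I$. Passing to shortest representatives in $W_I\backslash W$ preserves the order, so $v\le w$. Next, if $\ga\in\Phi^+$ and $u<s_\ga u$, then
\[
\lag u\lambda-s_\ga u\lambda,\sigma\rag=\lag\lambda,u^{-1}\ga^\vee\rag\lag\ga,\sigma\rag\ge0 .
\]
Equality requires $u^{-1}\ga\in\Phi_J$ or $\ga\in\Phi_I$, and then $u$ and $s_\ga u$ are in the same double coset. Now sum along a Bruhat chain from $v$ to $w$ and use (1).

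(4). The first equality follows from \eqref{eq:weights} and $v\Phi_J^+\subset\Phi^-$. For the second, the path $(vP,te)$ is pointwise fixed by $\bfT$, so $T_{p_v}Y$ also has the weights \eqref{eq:weights}. Consider the factors of $D_v^{\emptyset,J}$. Those with $v\be\in\Phi_I$ are the $\theta(-a_\ga)$ with $\ga\in\Phi_I^+$, and they give $\kappa$. Those with $v\be\notin\Phi_I$ come from the $\sigma$-repelling part of $T_{p_v}Y\cong T_{p_v}X\oplus\fg/\fg^f$, which is $N_v^-\oplus R$.
\end{proof}

\subsection{The dual variety}\label{subsec:dual}
Let $G^\vee$ be the Langlands dual group. We identify its Weyl group with $W$, and index its simple roots by $\Sigma$. Write $z^*=-w_0z$ and $J^*=-w_0J$, and define
\[
X^!=X_{G^\vee}(J^*,I),\qquad w^!=w_0w^{-1}.
\]
The Levi subgroups attached to $J$ and $J^*$ are conjugate. The star only serves to make the chamber dominant on both sides.

Since $(w^!)^{-1}J^*=-wJ$ and $w^!I=w_0w^{-1}I$, the map $w\mapsto w^!$ is a bijection $W(I,J)\to W(J^*,I)$. It reverses the Bruhat order. Objects attached to $X^!$ carry the superscript $!$. We identify $\fA^!\times\fK^!\times E$ with $\fA\times\fK\times E$ by
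\begin{equation}\label{eq:mirror}
\bfa^!=\bfz^*,\qquad \bfz^!=\bfa,\qquad \ep^!=-\ep .
\end{equation}
This identification is compatible with \eqref{eq:spec}:
\begin{equation}\label{eq:compat}
a^!=\bfz^*+\hbar\rho_{J^*}=z^*,\qquad z^!=\bfa-\hbar\rho_I^\vee=a .
\end{equation}

\section{Elliptic stable envelopes}

This section fixes the line bundles in which the stable envelopes take values. The properties of elliptic cohomology that we need are listed in Appendix~\ref{sec:app}.

\subsection{The line bundles}
The bundles $G\times^P\bbC_\nu$, $\nu\in X^*(P)$, define a Chern class map
\[
x:\Ell_\bfT(X)\to\Hom(X^*(P),E).
\]
At $p_v$ it is given by $x=v^{-1}a$. Let $\calU$ be the pullback of the Poincar\'e bundle under $(\bfz+\ep\lambda,x)$. On $\Ell_\bfT(X)\times\fK$, define
\[
\calS=\Theta(T_{G/P}-R)\otimes\calU .
\]
Up to a summand on which $A$ acts trivially, $T_{G/P}-R$ is a polarization of $X$. So $\calS$ is the usual line bundle of \cite{AO21}, with a shift of the origin of $\fK$. For $v\in W(I,J)$, let
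\[
\calS_v=\calS|_{p_v}\otimes\Theta(-N_v^-),
\]
which is a line bundle on $\fA\times\fK\times E$. Put
\begin{align*}
q(x,z)&=\sum_{\be\in\Phi^+}(x_\be^2+\hbar x_\be)+2\lag z,x\rag,\\
Q_v(a,z)&=2\lag vz,a\rag+2\hbar\lag\rho,a\rag-\ell(v)\hbar^2 .
\end{align*}
Expanding the squares, and using $z=\bfz+\hbar\rho_J$, gives
\begin{equation}\label{eq:forms}
\sum_{\be\in\Phi^+\setminus\Phi_J}(x_\be^2+\hbar x_\be)+2\lag\bfz,x\rag
+\sum_{\be\in\Phi_J^+}(\hbar+x_\be)^2=q(x,z)+|\Phi_J^+|\hbar^2 .
\end{equation}
The first two terms on the left form the index of $\Theta(T_{G/P})\otimes\calU$.

\begin{lemma}\label{lem:index}
The index of $\calS_v$ is $Q_v+c\hbar^2$, where $c=|\Phi_J^+|+\sum_{\ga\in\Phi_I^+}\hgt(\ga)^2$.
\end{lemma}

\begin{proof}
We have $2v\rho=2\rho-2\sum_{\ga\in\Phi(v)}\ga$. Hence subtracting the index of $D_v$ from $q(v^{-1}a,z)$ leaves $Q_v$. This is the case $I=J=\emptyset$. The general case follows from it by \eqref{eq:forms} and Lemma~\ref{lem:geom}(4).
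\end{proof}

Thus $\calS_v$ has degree zero along $\fA$, that is, $\calS$ is attractive in the sense of \cite[Definition~1]{O21}. For fixed $(\bfz,\ep)$, the bundle $\calS_v\otimes\calS_w^{-1}$ on $\fA$ is trivial exactly when $vz-wz$ maps to zero in $X^*(A)\otimes E$. Let $\Delta\subset\fK\times E$ be the locus where this happens for some $v<w$ in $W(I,J)$. By Lemma~\ref{lem:geom}(3), $\Delta$ contains the resonant locus of \cite{O21}, and it meets every fiber $\fK\times\{\ep\}$ in a proper closed subset.

\subsection{Stable envelopes}
By \cite[Theorem~1]{O21}, stable envelopes exist and are unique for any attractive line bundle on a smooth quasi-projective variety whose attracting set is closed. In our situation, this gives for each $w\in W(I,J)$ a rational section $\Stab(w)$ of $\calS\otimes\calS_w^{-1}$, regular over the complement of $\Delta$. It is supported on the full attracting set of $p_w$, and it equals the class of $\Attr_w$ away from the lower attracting sets. Writing $|_v$ for restriction to $p_v$, we have in particular:
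\begin{enumerate}
\item[(S1)] $\Stab(w)$ is supported on $\Attr$;
\item[(S2)] $\Stab(w)|_w=D_w^{I,J}$, and $\Stab(w)|_v=0$ unless $v\le w$.
\end{enumerate}
The matrix appearing in \eqref{eq:intro} is
\[
M^X_{w,v}(\bfa,\bfz,\hbar)=\Stab(w)|_v\big/D_v^{I,J}.
\]

The following is the usual rigidity argument \cite{AO21,O21}, adapted to the Bruhat order.

\begin{lemma}\label{lem:rigid}
Let $\phi$ be a section of $\calS\otimes\calS_w^{-1}$ that is regular over a dense open subset of $\fK\times E$. If $\phi$ satisfies {\rm(S1)} and {\rm(S2)}, then $\phi=\Stab(w)$.
\end{lemma}

\begin{proof}
Put $d=\phi-\Stab(w)$. Refine the Bruhat order to a total order $\preceq$. The sets $\Attr_{\preceq v}=\bigcup_{u\preceq v}\Attr_u$ are closed by Lemma~\ref{lem:geom}.

Suppose that $d$ is supported on $\Attr_{\preceq v}$. On $X\setminus\Attr_{\prec v}$, it is then supported on the closed affine space $\Attr_v$. By the Thom isomorphism, it equals there $d_v[\Attr_v]$, where $d_v=d|_v/D_v^{I,J}$ is a section of $\calS_v\otimes\calS_w^{-1}$ regular along the general fiber $\fA$. If $v<w$, this bundle is non-trivial of degree zero on that fiber, so $d_v=0$. Otherwise $d_v=0$ by (S2). Hence $d$ is supported on $\Attr_{\prec v}$. Descending induction, which starts by (S1), gives $d=0$.
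\end{proof}

\section{Residue description for the full flag variety}\label{sec:res}

In this section $I=J=\emptyset$, so $X=T^*(G/B)$, and $\fK$ is the dual abelian variety of $\fA$. We write
\[
\St_w(v;a,z)=\Stab(w)|_v,\qquad M_{w,v}=M^X_{w,v}.
\]
The recursions and the duality below were found by Rim\'anyi and Weber for elliptic classes of Schubert varieties \cite{RW20,RW22}. We prove them directly for stable envelopes, since \S~\ref{sec:steps} depends on the exact shifts and signs.

\subsection{The residue conditions}
Call $(z,\ep)\in\fK\times E$ \emph{regular} if $\hbar\ne0$ in $E$ and $z$ has trivial stabilizer in $W$. Regular points lie outside $\Delta$.

The bundle $\calS$ is the pullback of $\calL(q)$. On the divisor $\{a_\ga=0\}\subset\fA$, the maps $x=v^{-1}a$ and $x=(s_\ga v)^{-1}a$ coincide. Therefore $\calS|_{p_v}$ and $\calS|_{p_{s_\ga v}}$ are canonically identified on that divisor.

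\begin{definition}\label{def:res}
Fix $w\in W$ and a regular point $(z,\ep)$. A family $(F_v)_{v\in W}$ of regular sections of the bundles $\calS|_{p_v}\otimes\calS_w^{-1}$ on $\fA$ is \emph{$w$-admissible} if
\begin{enumerate}
\item[i)] $F_v=F_{s_\ga v}$ on $\{a_\ga=0\}$, for all $\ga\in\Phi^+$;
\item[ii)] $F_v=0$ on $\{a_\ga=\hbar\}$, for all $\ga\in\Phi(v)$.
\end{enumerate}
\end{definition}

After division by the Euler class of $T_{vB}(G/B)$, these become the residue and vanishing conditions along $\fA$ that define the dynamical Hecke algebra of \cite{ZZ23}. For a similar description in type $A$, see \cite{RTV19}.

\begin{lemma}\label{lem:res}
\begin{enumerate}
\item The fixed point restrictions of a regular section of $\calS\otimes\calS_w^{-1}$ supported on $\Attr$ are $w$-admissible.
\item A $w$-admissible family is determined by $F_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). The invariant curve joining $vB$ and $s_\ga vB$ is pointwise fixed by $\ker\ga$, which gives i). For $\ga\in\Phi(v)$, the line $\{vB\}\times\fg_{-\ga}$ lies in $X$, has weight $\hbar-a_\ga$, and meets $\Attr=\mu^{-1}(\fn)$ only at its origin. The Thom isomorphism for this line gives ii).

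(2). Let $F$ be a non-zero admissible family, and let $v$ be maximal with $F_v\neq0$. It suffices to show that $v=w$. For $\ga\in\Phi^+\setminus\Phi(v)$ we have $s_\ga v>v$, so $F_v$ vanishes on $\{a_\ga=0\}$. Together with ii), this shows that $F_v$ vanishes on the divisor of $D_v$, which is reduced. Hence $F_v/D_v$ is a non-zero regular section of the degree zero bundle $\calS_v\otimes\calS_w^{-1}$. This forces $vz=wz$, so $v=w$.
\end{proof}

\subsection{The Demazure-Lusztig operators}
Let $\al\in\Sigma$ and $s=s_\al$, and write $\xi=a_{v\al}$, $\zeta=z_\al$. On functions $F(v;a,z)$, define
\begin{align*}
(\tilde T_\al F)(v;a,z)&=\frac{\theta(\hbar+\xi)}{\theta(\xi)}F(vs;a,sz)
-\frac{\theta(\hbar)\theta(\xi+\zeta)}{\theta(\xi)\theta(\zeta)}F(v;a,sz),\\
T_\al&=\frac{\theta(\zeta)}{\theta(\hbar-\zeta)}\,\tilde T_\al .
\end{align*}
Up to sign conventions, $T_\al$ is the dynamical operator of \cite{RW20,ZZ23}. In $\tilde T_\al^2F$, the two terms containing $F(vs;a,z)$ cancel. By \eqref{eq:wp}, the coefficient of $F(v;a,z)$ is
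\[
\theta(\hbar)^2\big(\wp(\hbar)-\wp(\xi)\big)+\theta(\hbar)^2\big(\wp(\xi)-\wp(\zeta)\big)
=\frac{\theta(\zeta+\hbar)\theta(\zeta-\hbar)}{\theta(\zeta)^2}.
\]
Hence $T_\al^2=1$.

\begin{prop}\label{prop:DL}
If $ws>w$, then $\St_{ws}=\tilde T_\al\St_w$.
\end{prop}

\begin{proof}
Fix a regular point $(z,\ep)$, and put $F=\St_w(\,\cdot\,;a,sz)$ and $F'=\tilde T_\al\St_w$. The family $F$ is admissible at $(sz,\ep)$ by Lemma~\ref{lem:res}(1). Since $\Phi(ws)=\Phi(w)\sqcup\{w\al\}$, (S2) gives
\[
F'_{ws}=\frac{\theta(\hbar-a_{w\al})}{\theta(-a_{w\al})}D_w=D_{ws}.
\]
By Lemma~\ref{lem:res}, it remains to show that $F'$ is $ws$-admissible.

The two coefficients of $\tilde T_\al$ have indices $\hbar^2+2\hbar x_\al$ and $\hbar^2+2x_\al\zeta$, where $x=v^{-1}a$. We have
\begin{gather*}
q(sx,sz)+2\hbar x_\al=q(x,sz)+2x_\al\zeta=q(x,z),\\
Q_w(a,sz)-\hbar^2=Q_{ws}(a,z).
\end{gather*}
So $F'_v$ is a rational section of the required bundle.

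For ii), let $\ga\in\Phi(v)$. Then $F_v$ vanishes on $\{a_\ga=\hbar\}$. Either $\ga\in\Phi(vs)$, and $F_{vs}$ vanishes there too, or $\ga=-v\al$, and $\theta(\hbar+\xi)$ does.

We check regularity and i) at a general point of $\{a_\ga=0\}$. If $v\al\ne\pm\ga$, the coefficients are regular there and depend on $(v,a)$ only through $x$. So both properties are inherited from $F$.

Suppose that $v\al=\pm\ga$, so that $s_\ga v=vs$. By i), the sections $F_v$ and $F_{vs}$ are locally the restrictions to $x=v^{-1}a$ and $x=sv^{-1}a$ of one holomorphic section $H(a,x)$. Its quasi-periods in $x$ are given by $q(x,sz)$. Then $F'_v$ and $F'_{vs}$ are the restrictions of
\begin{equation}\label{eq:bracket}
\frac1{\theta(x_\al)}\Big[\theta(\hbar+x_\al)H(a,sx)-\frac{\theta(\hbar)\theta(x_\al+\zeta)}{\theta(\zeta)}H(a,x)\Big].
\end{equation}
Let $x_\al=m+n\tau$ with $m,n\in\bbZ$, so that $sx=x-(m+n\tau)\al^\vee$. The integer $k=\sum_{\be>0}\lag\be,\al^\vee\rag^2$ is even, and $\sum_{\be>0}\lag\be,\al^\vee\rag x_\be=kx_\al/2$. Thus \eqref{eq:index} gives
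\[
H(a,sx)=\exp\big(2\pi in(\hbar-\zeta)\big)H(a,x).
\]
By the quasi-periodicity of $\theta$, the bracket in \eqref{eq:bracket} vanishes at such $x$. So \eqref{eq:bracket} is holomorphic, which gives both regularity and i).
\end{proof}

Define
\[
C_w=\prod_{\be>0,\ w\be<0}\theta(z_\be)\prod_{\be>0,\ w\be>0}\theta(z_\be+\hbar),\qquad
K(v,w;a,z,\hbar)=C_w\St_w(v;a,z).
\]
By Proposition~\ref{prop:DL} and induction on $\ell(w)$, the function $K$ can have poles only where some $\theta(a_\ga)$ vanishes. It is holomorphic in $a$ for general $(z,\ep)$, so it is entire. We have
\begin{equation}\label{eq:MK}
M_{w,v}=K(v,w)/(D_vC_w).
\end{equation}
If $ws>w$, then $C_{ws}(z)/C_w(sz)=\theta(\zeta)/\theta(\hbar-\zeta)$. Together with $T_\al^2=1$, this yields
\begin{equation}\label{eq:right}
K(\,\cdot\,,ws_\al)=T_\al K(\,\cdot\,,w)\qquad\text{for all }w\in W .
\end{equation}

\subsection{The Langlands dual operators}
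We denote by $K^\vee$, $M^\vee$, $D^\vee$, $C^\vee$ the functions attached in the same way to $G^\vee$.

\begin{lemma}\label{lem:left}
Let $s=s_\al$ be a simple reflection, $b=a_\al$ and $\eta=z_{w^{-1}\al}$. Then
\begin{multline}\label{eq:left}
\theta(\eta)\theta(\hbar-b)K(sv,w;sa,z,\hbar)\\
=\theta(\hbar)\theta(b+\eta)K(v,w;a,z,\hbar)+\theta(b)\theta(\hbar+\eta)K(v,sw;a,z,\hbar).
\end{multline}
\end{lemma}

\begin{proof}
First let $w=1$. The product $\Pi=\prod_{\be\in\Phi^+\setminus\{\al\}}\theta(-a_\be)\theta(z_\be+\hbar)$ is invariant under $a\mapsto sa$ and under $z\mapsto sz$. By \eqref{eq:right}, the non-zero values of $K(\,\cdot\,,1)$ and $K(\,\cdot\,,s)$ are
\begin{gather*}
K(1,1)=-\theta(b)\theta(\hbar+\eta)\Pi,\\
K(1,s)=\theta(\hbar)\theta(b+\eta)\Pi,\qquad
K(s,s)=\theta(\eta)\theta(\hbar-b)\Pi .
\end{gather*}
These satisfy \eqref{eq:left}.

Now let $\be\in\Sigma$. The operator $T_\be$ commutes with $F(v;a,z)\mapsto F(sv;sa,z)$. It also satisfies $T_\be\, g(a,z)=g(a,s_\be z)\,T_\be$ for any function $g$ independent of $v$. Applying $T_\be$ to \eqref{eq:left} for $w$, and using \eqref{eq:right}, we therefore get \eqref{eq:left} for $ws_\be$.
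\end{proof}

\begin{prop}\label{prop:flag}
For all $v,w\in W$,
\[
M_{w,v}(a,z,\hbar)=(-1)^{\ell(v)+\ell(w)}M^\vee_{v^!,w^!}(z^*,a,-\hbar).
\]
\end{prop}

\begin{proof}
Put $K'(v,w;a,z,\hbar)=(-1)^{\ell(v)+\ell(w)}K^\vee(w^!,v^!;z^*,a,-\hbar)$. Evaluate \eqref{eq:right} for $G^\vee$ at $(w^!,v^!;z^*,sa,-\hbar)$. Then $\xi=-\eta$ and $\zeta=-b$, and $u^!s=(su)^!$ for all $u$. Suppressing the arguments $z^*$ and $-\hbar$, we obtain
\begin{multline*}
\theta(\eta)\theta(\hbar-b)K^\vee(w^!,(sv)^!;sa)\\
=-\theta(\hbar)\theta(b+\eta)K^\vee(w^!,v^!;a)+\theta(b)\theta(\hbar+\eta)K^\vee((sw)^!,v^!;a).
\end{multline*}
This says that $K'$ satisfies \eqref{eq:left}.

The definitions give
\begin{equation}\label{eq:CD}
D^\vee_{w^!}(z^*,-\hbar)=(-1)^{|\Phi^+|}C_w(z,\hbar),\qquad
C^\vee_{v^!}(a,-\hbar)=(-1)^{|\Phi^+|}D_v(a,\hbar).
\end{equation}
Hence, by (S2), $K(w_0,w)$ and $K'(w_0,w)$ are both equal to $\delta_{w,w_0}D_{w_0}C_{w_0}$. A solution of \eqref{eq:left} is determined by its values at $v=w_0$, so $K=K'$. Now use \eqref{eq:MK} and \eqref{eq:CD}.
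\end{proof}

\section{Specialization in steps}\label{sec:steps}

We return to arbitrary $I$ and $J$. Under \eqref{eq:spec}, $a_\ga$ becomes a negative multiple of $\hbar$ for $\ga\in\Phi_I^+$, and $z_\be$ becomes a positive multiple of $\hbar$ for $\be\in\Phi_J^+$. For the other positive roots, they depend non-trivially on $\bfa$ and on $\bfz$ respectively. So $D_vC_w$ does not vanish identically on the locus \eqref{eq:spec}, and by \eqref{eq:MK} every $M_{w,v}$ can be restricted to it.

\begin{theorem}\label{thm:sub}
Let $X=X_G(I,J)$. For all $v,w\in W(I,J)$,
\[
M^X_{w,v}(\bfa,\bfz,\hbar)=M_{w,v}(\bfa-\hbar\rho_I^\vee,\ \bfz+\hbar\rho_J,\ \hbar).
\]
\end{theorem}

With Proposition~\ref{prop:DL}, this computes $\Stab(w)$ from any reduced word for $w$. The proof occupies the rest of this section. We first specialize $z$, which passes from $T^*(G/B)$ to $Y$. We then specialize $a$, which passes from $Y$ to $X$.

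The two steps are analogous to the NS5 and D5 resolutions of \cite{BR25}. For the first, \cite{BR25} uses a push-forward along a forgetful map, as does \cite{KRW20} for Schubert varieties, and this produces a sum of many terms. We pull back instead, which produces a single term.

\subsection{From the full flag variety to a partial one}

\begin{lemma}\label{lem:step1}
Theorem~\ref{thm:sub} holds for $I=\emptyset$.
\end{lemma}

\begin{proof}
Consider the correspondence
\[
Y\xleftarrow{\ \pi\ }Z=\{(gB,y):y\in\Ad(g)\fn_J\}\xrightarrow{\ \iota\ }T^*(G/B).
\]
The map $\iota$ is the inclusion of a subbundle, and its normal bundle has Chern roots $\hbar+x_\be$, $\be\in\Phi_J^+$. For $w\in W(\emptyset,J)$, put
\[
\phi=\iota_*\pi^*\Stab^Y(w).
\]
By \eqref{eq:forms} and Lemma~\ref{lem:index}, $\phi$ is a section of the bundle of index $q(x,z)-Q_w$, with $z=\bfz+\hbar\rho_J$. This is the bundle $\calS\otimes\calS_w^{-1}$ of \S~\ref{sec:res}. Both $\pi$ and $\iota$ preserve $y$, so $\phi$ is supported on the attracting set $\{y\in\fn\}$. For $v\in W(\emptyset,J)$, Lemma~\ref{lem:geom}(4) gives
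\[
\phi|_v=\Stab^Y(w)|_v\prod_{\be\in\Phi_J^+}\theta(\hbar+a_{v\be})=M^Y_{w,v}\,D_v .
\]
In particular, $\phi|_w=D_w$.

For general $(\bfz,\ep)$, the point $(z,\ep)$ is regular. Indeed, regularity is an open condition, and for $\bfz=\ep\lambda$ we have $z=2\ep\rho$, which has trivial stabilizer when $\ep$ is not torsion. Lemma~\ref{lem:res} now shows that $\phi|_v=\St_w(v;a,z)$ for all $v$. Dividing by $D_v$ proves the lemma.
\end{proof}

\subsection{From a partial flag variety to the Slodowy variety}
The section $\Stab^Y(w)$ is regular in the equivariant parameters. It can therefore be pulled back along $\bfT\to T\times\bbC^*$ and restricted to any $\bfT$-stable subvariety of $Y$.

\begin{lemma}\label{lem:step2}
For $w\in W(I,J)$, we have $\Stab^Y(w)|_X=\kappa\,\theta(R)\Stab^X(w)$.
\end{lemma}

\begin{proof}
The main point is divisibility by $\theta(R)$. To see it, we restrict first to a larger variety. Let $X'$ be the open subset of $\mu^{-1}(S+\fu^-)$ on which $\mu$ is transverse to $S+\fu^-$. It is smooth and $\bfT$-stable, and it contains $X$. Moreover, $X$ is the zero locus of the equivariant map
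\[
X'\to R,\qquad (gP,y)\mapsto y-e \bmod \fg^f .
\]
This map is a submersion along $X$, because $\mu$ is transverse to $S$. So $X$ is closed in $X'$, and its normal bundle is the trivial bundle with fiber $R$.

The class $\Stab^Y(w)$ is supported on $\mu^{-1}(\fn)$. By Lemma~\ref{lem:geom}(2),
\[
X'\cap\mu^{-1}(\fn)=\Attr\subset X .
\]
By the Thom isomorphism with supports, $\Stab^Y(w)|_{X'}$ is, locally on the base, the push-forward of a class $\psi$ on $X$ supported on $\Attr$. Restricting back to $X$ gives
\[
\Stab^Y(w)|_X=\theta(R)\,\psi .
\]
The weights of $R$ are non-zero, so $\theta(R)$ is not a zero divisor, by Lemma~\ref{lem:flat}. Hence the local classes $\psi$ are unique, and they glue.

By Lemma~\ref{lem:geom}(4), $\phi=\psi/\kappa$ is a section of $\calS\otimes\calS_w^{-1}$. As $\kappa$ depends only on $\hbar$, the section $\phi$ is regular over a dense open subset of $\fK\times E$. It satisfies (S1). The path $(vP,te)$ of $\bfT$-fixed points shows that $\Stab^Y(w)$ has the same restriction to $p_v$ as to $(vP,0)$. Using Lemma~\ref{lem:geom}(4) once more, we get
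\begin{equation}\label{eq:step2}
\phi|_v=D_v^{I,J}\cdot M^Y_{w,v}\big|_{a=\bfa-\hbar\rho_I^\vee}.
\end{equation}
So $\phi$ satisfies (S2), and $\phi=\Stab^X(w)$ by Lemma~\ref{lem:rigid}.
\end{proof}

Equation \eqref{eq:step2} and Lemma~\ref{lem:step1} prove Theorem~\ref{thm:sub}.

\begin{example}
Let $G=SL_3$, $I=\{\al_1\}$ and $J=\emptyset$. Then $X$ is the resolved $A_2$-singularity, and $W(I,J)=\{1,s_2,s_2s_1\}$. Write $b=a_{\al_2}$, $z_i=z_{\al_i}$, and
\[
\delta(u,u')=\frac{\theta(\hbar)\theta(u+u')}{\theta(u)\theta(u')}.
\]
The three diagonal restrictions are $\theta(-b)$, $\theta(\hbar-b)$ and $\theta(2\hbar-b)$. Theorem~\ref{thm:sub} gives
\begin{gather*}
M^X_{s_2,1}=-\delta(b,z_2),\qquad M^X_{s_2s_1,s_2}=-\delta(b-\hbar,z_1),\\
M^X_{s_2s_1,1}=-\delta(b,z_1+z_2)\frac{\theta(z_1-\hbar)}{\theta(z_1)} .
\end{gather*}
The poles in $z$ lie along tangent weights of $X^!=T^*\mathbb{P}^2$.
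\end{example}

\section{Conclusions}

\subsection{Mirror symmetry of stable envelopes}

\begin{theorem}\label{thm:main}
Let $G$ be a connected complex reductive group, and let $I,J\subset\Sigma$. Put $X=X_G(I,J)$ and $X^!=X_{G^\vee}(J^*,I)$. Then, for all $v,w\in W(I,J)$,
\[
M^X_{w,v}(\bfa,\bfz,\hbar)=(-1)^{\ell(v)+\ell(w)}\,M^{X^!}_{v^!,w^!}(\bfz^*,\bfa,-\hbar).
\]
\end{theorem}

\begin{proof}
Restrict the identity of Proposition~\ref{prop:flag} to the locus \eqref{eq:spec}. By Theorem~\ref{thm:sub} for $G$, the left side becomes $M^X_{w,v}$. By \eqref{eq:compat} and Theorem~\ref{thm:sub} for $G^\vee$, the function $M^\vee_{v^!,w^!}$ becomes $M^{X^!}_{v^!,w^!}$.
\end{proof}

\begin{example}
Let $G$ be of type $E_6$, with $I=\emptyset$ and $J$ of type $D_5$. Then $X$ is the cotangent bundle of the Cayley plane, of dimension $32$, and $X^!$ is a resolved Slodowy slice of dimension $4$. The theorem identifies their $27\times27$ matrices of stable envelopes.
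\end{example}

\subsection{The duality interface}
Using $\ep^!=-\ep$, form the fiber product
\[
\fE=\Ell_\bfT(X)\times_E\Ell_{\bfT^!}(X^!).
\]
By Lemma~\ref{lem:flat} and \eqref{eq:mirror}, it is finite and flat over $\fA\times\fK\times E$. By the K\"unneth formula, it is the $A\times A^!\times\bbC^*$-equivariant elliptic cohomology scheme of $X\times X^!$. Both $\calS$ and $\calS^!$ pull back to $\fE$.

We have $\lag z^*,w^!a\rag=-\lag wz,a\rag$ and $\ell(w)+\ell(w^!)=|\Phi^+|$. So by Lemma~\ref{lem:index}, the index of $\calS_w\otimes\calS^!_{w^!}$ does not depend on $w$. Let $\calN$ be the line bundle on $\fA\times\fK\times E$ with this index, and define
\[
\fM=\calS\otimes\calS^!\otimes\calN^{-1}.
\]
The restriction of $\fM$ to $X\times\{p_{w^!}\}$ is $\calS\otimes\calS_w^{-1}\otimes\Theta(N^-_{w^!})$, and symmetrically for $\{p_v\}\times X^!$.

\begin{theorem}\label{thm:interface}
There is a unique regular section $\fm\in H^0(\fE,\fM)$ such that, for all $v,w\in W(I,J)$,
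\begin{align*}
\fm|_{X\times\{p_{w^!}\}}&=(-1)^{\ell(w)}\,\theta(N^-_{w^!})\,\Stab^X(w),\\
\fm|_{\{p_v\}\times X^!}&=(-1)^{\ell(v)}\,\theta(N^-_v)\,\Stab^{X^!}(v^!).
\end{align*}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main}, the two right hand sides agree at $(p_v,p_{w^!})$. Over the generic point of $\fA\times\fK\times E$, the scheme $\fE$ is the disjoint union of its fixed point components. So these common values define a unique rational section $\fm$ of $\fM$, and it has the stated restrictions. We must show that $\fm$ is regular.

Let $Z^!\subset\fK\times E$ be the union of $\Delta$ and the divisors $\{\chi=0\}$, where $\chi$ runs over the tangent weights at the fixed points of $X^!$. By Lemma~\ref{lem:flat}, over the complement of $Z^!$ the scheme $\fE$ is the disjoint union of the parts corresponding to $X\times\{p_{w^!}\}$. The first formula shows that $\fm$ is regular there. Define $Z\subset\fA\times E$ in the same way, from $\Delta^!$ and the tangent weights of $X$. The second formula shows that $\fm$ is regular over the complement of $Z$.

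Thus $\fm$ is regular over the complement of $Z\times_EZ^!$. The fixed points of $A$ and of $A^!$ are isolated, so no tangent weight is a multiple of $\ep$. Consequently, for every $\ep$, the fibers of $Z$ and $Z^!$ are proper closed subsets of $\fA$ and $\fK$. Hence $Z\times_EZ^!$ has codimension at least two in the smooth variety $\fA\times\fK\times E$. The direct image of $\fM$ on this variety is locally free, so $\fm$ extends by Hartogs' theorem.
\end{proof}

\begin{corollary}\label{cor:poles}
The section $\theta(N^-_{w^!})\Stab^X(w)$ is regular on all of $\Ell_\bfT(X)\times\fK$. That is, the polar divisor of $\Stab^X(w)$ is bounded by the sum of the divisors $\{\chi=0\}$ over the repelling weights $\chi$ of $X^!$ at $p_{w^!}$.
\end{corollary}

\begin{proof}
Up to sign, this section is a restriction of $\fm$.
\end{proof}

\begin{remark}\label{rem:scope}
The parameters in Theorems~\ref{thm:main} and~\ref{thm:interface} come from the center of $L_I$ and the characters of $P_J$. Some of the varieties have further symmetries or further line bundles. An example is $T^*\mathbb{P}^{2n-1}$, viewed as a variety for $Sp_{2n}$. We make no assertion about the additional parameters in such cases.

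Likewise, the order that $w\mapsto w^!$ is shown to reverse is the Bruhat order. It refines the attracting orders on both sides by Lemma~\ref{lem:geom}(3). The definition in \cite{KS20} asks in addition that the attracting orders themselves be opposite, which we neither use nor prove.
\end{remark}

Kononov and Smirnov \cite{KS20} use degenerations of a duality interface to describe wall-crossing for $K$-theoretic stable bases. It would be interesting to compute these degenerations for the section $\fm$, starting from Theorem~\ref{thm:sub}.

\appendix
\section{Equivariant elliptic cohomology}\label{sec:app}

We list the facts used above, and refer to \cite{Ga14}, \cite[\S~2]{AO21} and \cite{O21}. For a torus $\bfT$ and a $\bfT$-variety $X$, the scheme $\Ell_\bfT(X)$ is finite over $E_\bfT=X_*(\bfT)\otimes E$. It is functorial in $(\bfT,X)$ and homotopy invariant, and pairs have long exact sequences. A section of a line bundle on it is \emph{supported} on a closed invariant subset $\Lambda$ if its restriction to $\Ell_\bfT(X\setminus\Lambda)$ is zero. Such a section lifts, locally on $E_\bfT$, to the cohomology of the pair $(X,X\setminus\Lambda)$.

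\emph{Thom isomorphism.} An equivariant vector bundle $V$ defines a line bundle $\Theta(V)$, multiplicatively in $V$. It has an Euler section $\theta(V)$, the product of the theta functions of the Chern roots. Let $X\subset X'$ be a closed invariant submanifold with normal bundle $V$, and let $\Lambda\subset X$ be a closed invariant subvariety. Push-forward identifies the cohomology of $(X,X\setminus\Lambda)$, twisted by $\Theta(-V)$, with that of $(X',X'\setminus\Lambda)$. Push-forward followed by restriction to $X$ is multiplication by $\theta(V)$.

\emph{Localization.} For $t\in E_\bfT$, let $\bfT_t$ be the intersection of the kernels of the characters that vanish at $t$. The inclusion $X^{\bfT_t}\subset X$ induces an isomorphism on $\Ell_\bfT$ over a neighborhood of $t$.

\begin{lemma}\label{lem:flat}
Let $X=X_G(I,J)$. Then $\Ell_\bfT(X)$ is finite and flat over $\fA\times E$. Over the locus where no tangent weight at a fixed point vanishes, it is the disjoint union of the schemes $\Ell_\bfT(p_v)$.
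\end{lemma}

\begin{proof}
For large $k$, the cocharacter $t\mapsto(\sigma(t),t^k)$ contracts $S$ to $e$, and its fixed points on $X$ are the $p_v$. Since $\mu$ is projective, the Bia{\l}ynicki-Birula decomposition filters all of $X$ by invariant affine spaces. By the Thom isomorphism and the long exact sequences, the cohomology of $X$ is even, and it is an iterated extension of line bundles on $\fA\times E$. This proves flatness.

Suppose that no tangent weight vanishes at $t$. Every component of the smooth variety $X^{\bfT_t}$ is closed and $\bfT$-stable, so it contains some $p_v$. Its tangent space there is zero. Hence $X^{\bfT_t}=\{p_v\}_{v\in W(I,J)}$, and localization gives the second assertion.
\end{proof}

\end{document}
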